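\documentclass{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{cite}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\tOm}{\tilde{\Omega}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\code}{\mathrm{code}}
\newcommand{\idx}{\mathrm{tag}}

\title{Reporting Duplicates and Longest Common Substrings in Sublinear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The \emph{LCS reporting problem} is to print all longest common substrings of two read-only strings of total length $n$. With $S$ bits of working memory, repeated scanning solves it in $\tO(n^2/S)$ time. The best lower bound, inherited from collision finding, was $\tOm(n^{3/2}/\sqrt S)$. We close this gap by showing that every randomized algorithm needs $\tOm(n^2/S)$ time. The bound holds over four letters, when answers may be printed in any order and any number of times, and when longest common extension queries take unit time. The same tight bound holds for printing the duplicates of a list and the intersection of two lists. For quantum algorithms that print two positions per answer, we determine the complexity of both list problems to be $\tilde\Theta(n^{3/2}/\sqrt S)$, improving the lower bound $\Omega(n^{4/3}/S^{1/3})$.
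\end{abstract}

\section{Introduction}

Let $A$ and $B$ be strings of total length at most $n$. The \emph{LCS reporting problem} is to print, for each distinct longest common substring (LCS) of $A$ and $B$, a position where it starts in $A$. Two problems on a list of $n$ integers lie at its core. The \emph{duplicates problem} is to print the values that occur at least twice. The \emph{intersection problem} is to print the \emph{common} values, those that occur in both halves of the list. In all three problems nothing else may be printed, but answers may come in any order and may be repeated. The versions \emph{with witnesses} ask for two matching positions per answer.

These tasks arise in finding shared seeds of two genomes, in computing semijoins, and in meet-in-the-middle attacks. They are the search counterpart of the \emph{longest common extension} (LCE) problem, in which two positions are given and we ask how far the text matches from there. Bille, Gørtz, Knudsen, Lewenstein and Vildhøj~\cite{BGKLV} answer LCE queries in $\Oh(\tau)$ time using $\Oh(n/\tau)$ words. Later work gave matching lower bounds~\cite{Kos} and linear-time deterministic constructions~\cite{KS}, each for a range of $\tau$. So the cost of comparing two given positions in small space is well understood. Our subject is the cost of finding the positions.

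We consider the running time $T$ achievable with $S$ bits of working memory, when the input is read-only and the output is write-only. With linear space, a suffix tree solves all three problems in linear time. With less space, one can load a batch of candidates, scan the input for them, and repeat, which takes $\tO(n^2/S)$ time. Kociumaka, Starikovskaya and Vildhøj~\cite{KSV} obtained this trade-off for finding one LCS. Ben-Nun et al.~\cite{BGKK} improved it to $\tO(n+n^2/(\ell S))$ when the LCS has length $\ell$.

Scanning is not always optimal. If no value is repeated within a half, then collision search~\cite{vOW} solves the intersection problem in $\tO(n^{3/2}/\sqrt S)$ time~\cite{BCM,CJWW,LZ}. Bansal et al.~\cite{BGNV} extended the method to lists with repetitions. With a random oracle, they find a common value in $\tO(n^{3/2}\sqrt{f/S})$ time if no value occurs more than $f\le n/S$ times.

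As for lower bounds, Beame~\cite{Beame} proved $TS=\Omega(n^2)$ for printing the values that occur exactly \emph{once}. Such an answer cannot be confirmed without reading the whole list, whereas two probes confirm a duplicate. For intersections and duplicates, Patt-Shamir and Peleg~\cite{PP} proved $TS=\Omega(n^{3/2})$, and Chakrabarti and Chen~\cite{CC} and Dinur~\cite{Dinur} proved $T^2S=\tOm(n^3)$. Hamoudi and Magniez~\cite{HM} proved $T^3S=\Omega(n^4)$ for quantum algorithms. For general inputs this left polynomial gaps in both models.

\begin{table}[t]
\centering\footnotesize
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|c|l|}
\hline
\textbf{Problem} & \textbf{Upper bound} & \textbf{Lower bound} & \textbf{Lower bound from}\\
\hline
\multicolumn{4}{|c|}{Randomized}\\
\hline
all three & $n^2/S$ & $n^{3/2}/\sqrt S$ & \cite{CC,Dinur}\\
all three & $n^2/S$ & $n^2/S$ & Theorems~\ref{thm:lists} and~\ref{thm:lcs}\\
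lists, multiplicity $f\le n/S$ & $n^{3/2}\sqrt{f/S}$ $^\dagger$ & $n^{3/2}\sqrt{f/S}$ & Theorem~\ref{thm:lists}\\
LCS of length $\ell\le n/S$ & $n^2/(\ell S)$ $^\dagger$ & $n^2/(\ell S)$ & Theorem~\ref{thm:long}\\
\hline
\multicolumn{4}{|c|}{Quantum}\\
\hline
lists, with witnesses & $n^{3/2}/\sqrt S$ & $n^{4/3}/S^{1/3}$ & \cite{HM}\\
lists, with witnesses & $n^{3/2}/\sqrt S$ & $n^{3/2}/\sqrt S$ & Theorem~\ref{thm:quantum}\\
\hline
\end{tabular}
\smallskip
\caption{Reporting time with $S$ bits or qubits, $\log n\le S\le n$, ignoring polylogarithmic factors. The bounds marked $\dagger$ are the known times for finding one answer~\cite{BGNV,BGKK}.\label{tab:results}}
\end{table}

\paragraph{Our Results}
We prove the following unconditional lower bounds for every $S\ge\log n$.
\begin{itemize}
\item Randomized algorithms for duplicates or intersection need $TS=\Omega(n^2/\log^5 n)$. If multiplicities are at most $f\le n/S$, they need $T=\tOm(n^{3/2}\sqrt{f/S})$. The same bounds hold for deciding whether a verification oracle accepts some duplicate.
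\item Randomized LCS reporting over four letters needs $TS=\Omega(n^2/\log^7 n)$, even with unit-time LCE queries.
\item If the LCS is promised to have length $\ell$, then randomized LCS reporting needs $TS=\tOm(n^2/\ell)$.
\item Quantum algorithms for any of the three problems with witnesses need $T^2S=\tOm(n^3)$.
\end{itemize}

\noindent Thus, up to polylogarithmic factors and for the whole range of $S$, repeated scanning is optimal for all three problems, and scanning by Grover search is optimal for the two list problems on a quantum computer. Table~\ref{tab:results} compares the bounds with earlier work.

Two related questions remain open. Our bounds do not apply to computing only the length of the LCS. No time lower bound $n^{1+\Omega(1)}$ is known for any explicit decision problem in this model, see~\cite{BSSV,YZ}. Also, Hamoudi and Magniez~\cite{HM} conjecture the quantum bound for \emph{uniformly random} lists, and we prove it only for the worst case.

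Our hard lists follow Zipf's law: the $r$-th most frequent value has frequency roughly proportional to $1/r$. As in the method of Borodin and Cook~\cite{BC}, we cut the computation into windows of time. That method bounds the number of answers that one window can produce. Our new step is to bound a \emph{ratio}. A short window cannot tell rare duplicates from slightly more frequent ones, so whenever it prints many of the former, it prints even more of the latter. We apply this at all frequency scales, with shorter windows for more frequent values, and the wasted output multiplies from scale to scale. Yao~\cite{Yao} used a recursion over window lengths for comparison-based element distinctness. Our argument does not restrict how values are processed. In the quantum case we bound the ratio by the polynomial method.

\paragraph{Preliminaries}
Logarithms are binary, $n$ is even and sufficiently large, and $S\ge\log n$ is an integer. Throughout, $\lambda$ is the power of two with $\log n\le\lambda<2\log n$. A list is $x=x[1]\cdots x[n]$, with entries in $\{0,\ldots,2n^3-1\}$. A tilde hides factors polylogarithmic in $n$.

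We use the branching program model. A \emph{program} with time $T$ and space $S$ runs for $T$ steps and is always in one of $2^S$ states. The step number and the state determine one input position to probe. Together with the symbol read, they determine the next state and at most one item to print. A \emph{randomized algorithm} is a probability distribution over programs. Computation and randomness are therefore free, and the lower bounds apply to the word RAM, even with a random oracle.

\section{Randomized Trade-Off}\label{sec:randomized}

In this section we prove the following theorem. It covers both the duplicates problem and the intersection problem.

\begin{theorem}\label{thm:lists}
Let $f$ be an integer with $5\log n\le f\le n$, and consider a randomized algorithm with time $T$ and space $S$. Suppose that on every list in which no value occurs more than $f$ times, with probability at least $1/2$, it prints only values that occur at least twice and it prints at least $9/10$ of the common values. Then
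\[
T=\Omega\left(\min\left\{\frac{n^{3/2}}{\log^{3/2}n}\sqrt{\frac fS},\ \frac{n^2}{S\log^5n}\right\}\right).
\]
In particular, $f=n$ gives $TS=\Omega(n^2/\log^5n)$.
\end{theorem}

Let $M$ be the power of two with $n/(64\lambda)<M\le n/(32\lambda)$. Some lists with multiplicity two have $n/2$ common values, so $T\ge n/4$. This proves the theorem if $4\lambda^2S>M$. The theorem is also trivial if $T>n^2$. From now on we assume $4\lambda^2S\le M$ and $T\le n^2$.

\subsection{The Hard Distribution}

Let $K$ be the least power of two with
\[
K\ge\max\{4\lambda^2S,\ 4n/(\lambda f)\}.
\]
Then $K\le M$. Put $h=\log(M/K)$, so that $h+1\le\lambda$. The values are divided into \emph{classes} $0,1,\ldots,h$ and $\bot$. Class $a$ has $N_a$ values, each of probability $p_a$, where for $0\le s\le h$
\[
N_s=2^sK,\qquad p_s=\frac1{2\lambda N_s},\qquad N_\bot=n^3,\qquad p_\bot=\frac1{n^3}\Bigl(1-\frac{h+1}{2\lambda}\Bigr).
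\]
The probabilities sum to one. The largest is $p_0$, and $1/(2n^3)\le p_\bot\le1/n^3$.

To draw an input, we first choose a uniformly random \emph{labeling}, that is, a partition of a fixed universe of size $N_\bot+\sum_sN_s\le2n^3$ into classes of these sizes. We then draw $x[1],\ldots,x[n]$ independently with the probabilities above. The algorithm is not told the labeling. We ignore printed items that lie outside the universe.

\begin{lemma}\label{lem:typical}
With probability at least $0.99$, no value of class $\bot$ occurs twice, at least $M/2$ values of class $h$ are common, and no value occurs more than $f$ times.
\end{lemma}

\begin{proof}
The first property fails with probability at most $n^2N_\bot p_\bot^2\le1/n$. Since $p_h\ge16/n$, a value of class $h$ is missing from a given half with probability at most $e^{-8}$. By Markov's inequality, the second property fails with probability at most $4e^{-8}$. Finally $np_0\le f/8$, so a given value occurs $f$ or more times with probability at most $(enp_0/f)^f\le2^{-f}\le n^{-5}$. A union bound over the universe finishes the proof.
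\qed
\end{proof}

\subsection{A Single Window}

A \emph{tree of depth $L$} is a decision tree that makes at most $L$ probes to $x$ and prints a set of at most $L$ values at each leaf. We say that a value is \emph{seen $c$ times} at a leaf if the path to the leaf finds it at exactly $c$ distinct positions. The next lemma says that this count is essentially all that a shallow tree knows about the class of a value.

\begin{lemma}\label{lem:exchange}
Fix a leaf of a tree of depth $L$, let $v_1,v_2,\ldots$ be the values printed there, and suppose that $v_r$ is seen $c$ times. Condition on reaching the leaf and on the classes of $v_1,\ldots,v_{r-1}$. Let $\pi_a$ be the conditional probability that $v_r$ is in class $a$. Then for any two classes $a\ne b$,
\[
\pi_a\,(N_b-2L)\,p_b^{\,c}\ \le\ \pi_b\,N_a\,p_a^{\,c}.
\]
\end{lemma}

\begin{proof}
Under a labeling $\gamma$, the leaf is reached with probability $W(\gamma)=\prod_up_{\gamma(u)}^{c_u}$, where value $u$ is seen $c_u$ times. Let $\Gamma_a$ be the set of labelings that give $v_1,\ldots,v_{r-1}$ their prescribed classes and put $v_r$ in class $a$. Then $\pi_a$ is proportional to $\sum_{\gamma\in\Gamma_a}W(\gamma)$.

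Call a value \emph{untouched} if it is neither seen nor printed at the leaf. All but at most $2L$ values are untouched. Join $\gamma\in\Gamma_a$ to $\gamma'\in\Gamma_b$ if they differ by exchanging the classes of $v_r$ and an untouched value. Every $\gamma\in\Gamma_a$ has at least $N_b-2L$ neighbors, and every $\gamma'\in\Gamma_b$ has at most $N_a$. Each edge satisfies $W(\gamma)p_b^{\,c}=W(\gamma')p_a^{\,c}$. Summing over the edges gives the claim.
\qed
\end{proof}

We use one window length per class. Let $L_0$ be the power of two with $\sqrt{SK}/2<L_0\le\sqrt{SK}$, and let $L_s=N_s/(4\lambda)$ for $1\le s\le h$. Since $\sqrt{SK}\le K/(2\lambda)$, each length divides the next.

For a given tree, let $X_s$ be the number of values of class $s$ that it prints. Call the outcome \emph{clean} if no value of class $\bot$ is printed. Put $\rho=(\lambda+1)/(2\lambda-3)$, which is slightly more than $1/2$.

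\begin{lemma}\label{lem:window}
\emph{(a)} For a tree of depth $L_0$, the probability that the outcome is clean and $X_0>7S$ is at most $2^{-6S}$.

\noindent\emph{(b)} For $1\le s\le h$ and a tree of depth $L_s$, the probability that the outcome is clean and $X_s>\rho X_{s-1}+10\lambda S$ is at most $2^{-6S}$.
\end{lemma}

\begin{proof}
We first derive two inequalities from Lemma~\ref{lem:exchange} with $L=L_s$. Take $a=s$ and $b=\bot$. We have $N_\bot-2L\ge n^3/2\ge N_s$ and $(N_\bot-2L)p_\bot\ge1/4\ge N_sp_s$. Therefore, for $0\le s\le h$,
\begin{equation}\label{eq:once}
\pi_s\le\pi_\bot\qquad\text{if }c\le1.
\end{equation}
Next take $a=s\ge1$ and $b=s-1$. Here $2L=N_{s-1}/\lambda$, so the lemma gives $\pi_s(1-1/\lambda)\le2^{1-c}\pi_{s-1}$. Therefore
\begin{equation}\label{eq:twice}
\frac{\pi_s}{\lambda}\le\frac{\pi_{s-1}}{2\lambda-2}\qquad\text{if }c\ge2.
\end{equation}

For (b), give each printed value a weight. The weight is $0$ for class $\bot$, it is $1+\frac1\lambda$ for class $s$, it is $1-\frac1{2\lambda-2}$ for class $s-1$, and it is $1$ otherwise. Let $Z$ be the product of the weights. Given the leaf and the classes of the earlier printed values, the next weight has expectation
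\[
1-\pi_\bot+\frac{\pi_s}\lambda-\frac{\pi_{s-1}}{2\lambda-2}\le1,
\]
by \eqref{eq:once} or \eqref{eq:twice}. Hence $\E Z\le1$, and $Z\le e^{5S}$ except with probability $e^{-5S}\le2^{-6S}$. For a clean outcome, $Z\le e^{5S}$ means
\[
X_s\ln\Bigl(1+\frac1\lambda\Bigr)\le5S+X_{s-1}\ln\Bigl(1+\frac1{2\lambda-3}\Bigr).
\]
Using $y/(1+y)\le\ln(1+y)\le y$, we obtain $X_s\le5(\lambda+1)S+\rho X_{s-1}$.

For (a), use weight $0$ for class $\bot$, weight $2$ for values of class $0$ that are seen at most once, and weight $1$ otherwise. By \eqref{eq:once}, the product $Z$ has expectation at most $1$ given the leaf. Let $R$ be the number of values seen at least twice, which is determined by the leaf. For every labeling, a probe to a new position returns an already seen value with probability at most $L_0p_0$. Thus
\[
\E[2^RZ]\le\E[2^R]\le(1+L_0p_0)^{L_0}\le e^{S/(2\lambda)}\le2^S.
\]
A clean outcome has $2^{X_0}\le2^RZ$, so Markov's inequality gives the claim.
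\qed
\end{proof}

\subsection{Analysis}

We now prove Theorem~\ref{thm:lists}. A list with the properties in Lemma~\ref{lem:typical} has at most $2M$ common values, so a successful run misses at most $M/5$ of them. By averaging, we can fix a program such that, with probability at least $0.49$ over the labeling and $x$, it prints no value of class $\bot$ and at least $M/4$ distinct values of class $h$.

For each level $s=0,\ldots,h$, cut the $T$ steps into consecutive \emph{windows} of $L_s$ steps, where the last one may be shorter. Level $s$ has at most $2T/L_s$ windows. A window and a state at its start define a tree of depth $L_s$. There are at most $\lambda T2^S\le\lambda2^{3S}$ such trees in total. By a union bound, with probability at least $1-1/n$, the event in Lemma~\ref{lem:window} occurs for none of them. Fix a labeling and a list for which this holds and the program succeeds in the sense above. In every window, the program follows one of these trees and the outcome is clean.

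Let $Y_s$ be the sum, over the windows of level $s$, of the number of distinct values of class $s$ printed in the window. Then $Y_h\ge M/4$. Lemma~\ref{lem:window}(a) gives
\[
N_0Y_0\le K\cdot7S\cdot2T/L_0\le28\,T\sqrt{SK}.
\]
A window of level $s\ge1$ is a union of windows of level $s-1$. So if we sum $X_{s-1}$ over the windows of level $s$, we get at most $Y_{s-1}$. Lemma~\ref{lem:window}(b) now gives $Y_s\le\rho Y_{s-1}+10\lambda S\cdot2T/L_s$, that is,
\[
N_sY_s\le2\rho\,N_{s-1}Y_{s-1}+80\lambda^2ST.
\]
Since $2\rho\le1+3/\lambda$ and $h\le\lambda$, we have $(2\rho)^h\le e^3$. Unrolling the recurrence yields
\[
M^2/4\le N_hY_h\le e^3\bigl(28\,T\sqrt{SK}+80\lambda^3ST\bigr).
\]
Substituting $M=\Theta(n/\lambda)$ and $\sqrt{SK}=\Oh\bigl(\lambda S+\sqrt{Sn/(\lambda f)}\bigr)$ proves the theorem.
\qed

\subsection{Searching for One Marked Duplicate}

Collision search is often used to find a single ``golden'' collision, which is recognized by a separate test~\cite{vOW}. In the \emph{marked duplicate problem}, the algorithm has access to $x$ and to an oracle $V(i,j)$ on pairs of distinct positions. Either $V$ is identically $0$, or there is a duplicate $v$ such that $V(i,j)=1$ exactly when $x[i]=x[j]=v$. The task is to decide which case holds. A call to $V$ takes one step, so $\Oh(n)$ steps suffice if space is unlimited. The following reduction is in the spirit of~\cite{Dinur,HHL}, which also transfer bounds from long outputs to short outputs with the help of a second oracle.

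\begin{corollary}
The bounds of Theorem~\ref{thm:lists} hold for every randomized algorithm that decides the marked duplicate problem with probability at least $2/3$ on all lists with multiplicities at most $f$.
\end{corollary}

\begin{proof}
Reduce the error to $1/50$ by repetition. Simulate the algorithm, answering $0$ to each call $V(i,j)$, and print $x[i]$ if $x[i]=x[j]$. This takes $\Oh(T)$ steps and $\Oh(S)$ bits, and it prints only duplicates. Fix a duplicate $v$. With the same random choices, the run with $V=0$ and the run with $v$ marked are identical unless the simulation prints $v$. Hence $v$ is printed with probability at least $0.96$. By Markov's inequality, the simulation misses more than a tenth of the common values with probability at most $0.4$, and Theorem~\ref{thm:lists} applies.
\qed
\end{proof}

\section{Longest Common Substrings}\label{sec:lcs}

We now transfer the bound to strings over $\{\mathtt0,\mathtt1,\mathtt a,\mathtt b\}$ and give a matching algorithm. Both reductions start from an instance $x$ of the intersection problem with $m\le n$ entries. We append one fixed new value to each half, so that a common value always exists, and we suppress this value in the output. Let $w=4\lceil\log n\rceil$, and let $\code(v)$ be the $w$-bit binary representation of $v$. The string $A$ has one \emph{block} for each entry of the first half. The string $B$ is built from the second half in the same way, with $\mathtt b$ in place of $\mathtt a$. Hence every common substring of $A$ and $B$ is binary.

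\subsection{Unit-Time LCE Queries}\label{sec:lce}

\begin{theorem}\label{thm:lcs}
Every randomized algorithm that solves LCS reporting over four letters with probability at least $2/3$ has $TS=\Omega(n^2/\log^7n)$. This holds even if an LCE query for any two positions of the input takes one step.
\end{theorem}

\begin{proof}
Let $\idx(i)$ be the $\lceil\log n\rceil$-bit representation of $i$. Entry $i$ becomes the block
\[
\code(x[i])\ \mathtt a\ \idx(i)\ \mathtt a,
\]
so we can take $m=\Theta(n/\log n)$. The binary substrings of maximum length are the codes. Hence the longest common substrings are exactly the codes of the common values. A correctly printed position identifies an entry $i$, and we probe and print $x[i]$.

A substring as long as two blocks contains a whole tag together with the two letters around it, and this string occurs nowhere else. So the LCE of two different positions is shorter than two blocks. It is determined by $\Oh(1)$ entries of $x$, whose indices depend only on the two positions. Every step can thus be simulated with $\Oh(1)$ probes to $x$ and $\Oh(\log n)$ extra bits. Theorem~\ref{thm:lists} gives $TS=\Omega(m^2/\log^5m)$.
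\qed
\end{proof}

\noindent The same strings give this bound for reporting all common substrings of the given length $w=\Theta(\log n)$.

\subsection{Long Common Substrings}

If the LCS has length $\ell$, there is room for only about $n/\ell$ blocks, and padding alone would give $TS=\tOm(n^2/\ell^2)$. We regain a factor of about $\ell$ by hiding each code at a random offset. Here the algorithm accesses the strings by ordinary probes.

\begin{theorem}\label{thm:long}
Let $30\log n\le\ell\le n/10$. Every randomized algorithm that solves LCS reporting with probability at least $2/3$ on all four-letter inputs with LCS length $\ell$ has $TS=\Omega(n^2/(\ell\log^7n))$.
\end{theorem}

\begin{proof}
Put $R=\lfloor\ell/3\rfloor$ and $q=\lfloor R/(2w+4)\rfloor$, so $q\ge1$ and $q=\Theta(\ell/\log n)$. Choose independent uniform offsets $r_i\in\{0,\ldots,R\}$. Entry $i$ becomes the block
\[
\mathtt0^{r_i}\ \mathtt a\ \code(x[i])\ \mathtt0^{\ell-w}\ \mathtt a\ \mathtt0^{R-r_i},
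\]
so we can take $m=\Theta(n/\ell)$ with $m\ge2$. The runs of zeros between blocks have length at most $2R<\ell$. Hence the longest common substrings are the strings $\code(v)\mathtt0^{\ell-w}$ for the common values $v$.

A probe \emph{hits} a block if it falls on its code or on one of its two separators. All other probes return $\mathtt0$. By increasing $T$ and $S$ by constant factors, we may assume that a step that prints a position of $A$ probes the preceding position. A correct answer then hits its block.

Fix $x$, and run a program for $t$ steps from a fixed step number and state. Reveal for each probe whether it is a hit, and reveal the offset of a block when it is hit. A given probe is a hit for at most $w+2$ offsets. If a block has been probed fewer than $q$ times without a hit, then at least $R/2$ equally likely offsets remain, and the next probe into it hits with probability at most $1/q$. Let $Z$ count the blocks that are hit within their first $q$ probes. It follows that
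\[
\E Z\le t/q,\qquad \E\,2^Z\le e^{t/q},
\]
and at most $Z+t/q$ blocks are hit in total.

Taking the whole computation and a list with $m/2$ common values gives $T=\Omega(qm)$. This proves the theorem if $S\ge m$, so assume $S<m$ and $T\le n^2$. Cut the computation into segments of $qS$ steps. From a fixed starting state, a segment hits more than $9S$ blocks with probability at most $e^S2^{-8S}\le2^{-6S}$. There are at most $2^{3S}$ pairs of a segment and a state. So with probability at least $5/6$ over the offsets, no segment hits more than $9S$ blocks.

We obtain an algorithm for the intersection problem as follows. The offsets are part of its random choices. It simulates the string algorithm and keeps a table of the blocks hit in the current segment, stopping if the table exceeds $9S$ entries. It probes $x[i]$ only when block $i$ enters the table, and it prints each table entry at most once. Simulating all other steps is free. This takes $\Oh(T/q+S)=\Oh(T/q)$ steps and $\Oh(S\log n)$ bits, and succeeds with probability at least $1/2$. Theorem~\ref{thm:lists} gives $(T/q)\,S\log n=\Omega(m^2/\log^5m)$, which implies the claim.
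\qed
\end{proof}

\subsection{A Matching Algorithm}

The following standard algorithm shows that Theorem~\ref{thm:lcs} is tight up to polylogarithmic factors. For $1\le\tau\le n$, first compute the LCS length $\ell$ in $\Oh(n^2/\tau)$ time and $\Oh(\tau)$ words~\cite{KSV}. Then process the positions of $A$ in groups of $\tau$ consecutive positions. For each group, store the Karp-Rabin fingerprints~\cite{KR} of the length-$\ell$ substrings that start there in a hash table. Slide a window of length $\ell$ over $B$, and print each stored position when it is first matched. A group takes $\Oh(n)$ expected time, so the total is $\Oh(n^2/\tau)$, and the output is correct with high probability. Without the fingerprints, the same scans solve the two list problems.

\section{Quantum Trade-Off}\label{sec:quantum}

A quantum algorithm with time $T$ and space $S$ is a circuit on $S$ qubits with $T$ steps. A step makes one query to the input and then applies an arbitrary operation that does not depend on the input. This operation may print one pair of positions. The output is write-only, so we may regard a pair as measured when it is printed. This is the model of~\cite{HM}, except that printing a pair uses up a step. We say that a value $v$ is \emph{found} if a pair $i\ne j$ with $x[i]=x[j]=v$ is printed.

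\begin{theorem}\label{thm:quantum}
If a quantum algorithm finds all common values of every list with probability at least $1/2$, then $T^2S=\tOm(n^3)$. Consequently, this bound holds for the duplicates, intersection and LCS reporting problems with witnesses.
\end{theorem}

The claim for LCS reporting follows from the reduction in Section~\ref{sec:lce}. Each query to the strings, including an LCE query, is simulated by querying $\Oh(1)$ entries of $x$ and then uncomputing them.

The proof of the first claim follows the plan of Section~\ref{sec:randomized}. There is no leaf to condition on, so we need a replacement for Lemma~\ref{lem:exchange}. We will study the probability of finding $k$ specified values as a polynomial in their frequency. Related uses of univariate polynomials appear in the collision lower bound~\cite{AS}, in direct product theorems~\cite{Aar,KSW}, and in Zhandry's analysis of semi-constant distributions~\cite{Zha}.

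\subsection{Polynomials and Quantum Memory}

We need three known facts.

\begin{lemma}[\cite{BBCMW,AS}]\label{lem:degree}
If a quantum algorithm starts in a state independent of $x$ and makes $Q$ queries, then the probability of any set of outcomes is a real polynomial of degree at most $2Q$ in the indicators $[x[i]=v]$.
\end{lemma}

\begin{lemma}[\cite{Aar,KSW}]\label{lem:mixed}
If the $S$-qubit initial state of a computation is replaced by the maximally mixed state, then the probability of any set of outcomes decreases by a factor of at most $2^S$.
\end{lemma}

\begin{lemma}\label{lem:markov}
Let $g(t)=\sum_jg_jt^j$ be a real polynomial of degree at most $d$ with $|g|\le H$ on $[0,a]$. Then $|g_j|\le H\bigl(8d^2/(aj^2)\bigr)^j$ for all $j\ge1$.
\end{lemma}

\begin{proof}
By the inequality of V.~A.~Markov (see~\cite{Rivlin}), if a polynomial of degree at most $d$ is bounded by $1$ on $[-1,1]$, then its $j$-th derivative is bounded there by $d^{2j}/(1\cdot3\cdots(2j-1))$. Rescaling gives $|g_j|\le H(4d^2/a)^j/(2j)!$. Now use $(2j)!\ge(2j/e)^{2j}$ and $e^2<8$.
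\qed
\end{proof}

\subsection{The Hard Distribution}

Put $k=5S$ and $\beta=16(\lambda+1)^6$. Some lists have $n/2$ common values, so $T\ge n/2$. We may therefore assume $k\le n/\lambda^2$, and also $T\le n^2$. We redefine the parameters of the classes as
\[
N_s=k\beta^{2s},\qquad p_s=\frac1{2\lambda N_s}\qquad(0\le s\le h),
\]
where $h$ is the largest integer with $N_h\le n/\lambda^2$. Again $h+1\le\lambda$.

Choose a uniformly random partition of $\sum_sN_s$ fixed values into classes of these sizes. For every value $v$, draw $\xi_v$ independently and uniformly from $[0,1]$. A value $v$ of class $s$ gets probability $p_s\xi_v$. These probabilities sum to at most $1/2$, and one further \emph{blank} value gets the rest. The entries of $x$ are drawn independently from this distribution.

A value of class $h$ is missing from a given half with probability at most $\int_0^1e^{-\xi p_hn/2}\,d\xi\le2/(np_h)\le4/\lambda$. By Markov's inequality, at least $N_h/2$ values of class $h$ are common, except with probability $16/\lambda$.

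\subsection{A Single Window}

The window lengths are now $L_0=1$ and $L_s=k\beta^{s-1}$ for $1\le s\le h$. Each divides the next, and all are at most $n/\lambda^2$.

\begin{lemma}\label{lem:qwindow}
Let $1\le s\le h$, and run a quantum algorithm for at most $L_s$ steps from a fixed initial state. Let $X_a$ be the number of distinct values of class $a$ that it finds. Then
\[
\Pr\Bigl[X_s>2k+\frac{X_{s-1}}{2\beta}\Bigr]\le5n\cdot4^{-k}.
\]
\end{lemma}

\begin{proof}
Write $N=N_s$, $p=p_s$, $N'=N_{s-1}=N/\beta^2$ and $p'=p_{s-1}=\beta^2p$. Using extra memory, let the algorithm query both positions of every printed pair at the end. It then makes at most $3L_s$ queries, and the set $F$ of found values is part of its outcome.

Fix an integer $m$ with $1\le m\le L_s$, and let $W$ be the union of classes $s$ and $s-1$. For $0\le t\le1/(2k)$, consider the following experiment. Choose a uniformly random set $P$ of $k$ values of class $s$, and give each $v\in P$ probability $t\xi_v$ in place of $p\xi_v$. The blank value gets the remaining probability, which is nonnegative. Draw $x$, run the algorithm, and define
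\[
\varphi(t)=\Pr\bigl[P\subseteq F\text{ and }|F\cap W|\le m\bigr].
\]
The choice $t=p$ gives the original distribution, so
\begin{equation}\label{eq:moment}
\E\left[\binom{X_s}k\cdot[X_s+X_{s-1}\le m]\right]=\binom Nk\varphi(p).
\end{equation}
We establish three properties of $\varphi$.

\smallskip\noindent\emph{(i) $\varphi$ is a polynomial $\sum_jc_jt^j$ of degree at most $d=6L_s$.}
Fix the classes, $P$ and the numbers $\xi_v$, and apply Lemma~\ref{lem:degree}. The entries of $x$ are independent, so the expectation of a monomial is either zero or a product of at most $d$ probabilities of single values. Each of these is affine in $t$. Averaging over the fixed data does not increase the degree.

\smallskip\noindent\emph{(ii) $c_j=0$ for $j<2k$.}
If $P\subseteq F$, then every value of $P$ occurs at least twice in $x$. Hence $0\le\varphi(t)\le(nt)^{2k}$, and we let $t$ tend to $0$.

\smallskip\noindent\emph{(iii) $t^k\varphi(t)\le(mp'/N')^k$ for $0\le t\le p'$.}
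Note that $p'\le1/(2k)$. Let $G$ be the union of $P$ and class $s-1$. For $t=p'$, all values of $G$ are treated alike. So given $G$, $W$ and $F$, the set $P$ is a uniformly random $k$-subset of $G$. Therefore
\[
\varphi(p')\le\binom mk\Big/\binom{N'+k}k\le(m/N')^k.
\]
For $0<t<p'$, the input distribution with parameter $t$ is obtained from the one with parameter $p'$ by conditioning on $\xi_v\le t/p'$ for all $v\in P$. This event has probability $(t/p')^k$, whatever the classes and $P$ are. Hence $\varphi(t)\le(p'/t)^k\varphi(p')$.

\smallskip
Next we show that $\varphi$ is close to a polynomial of low degree on $[0,p']$. We have $d^2p'=18k/\lambda\le k$, and $0\le\varphi\le1$ on $[0,1/(2k)]$. For $0\le t\le p'$ and $j>k\lambda$, Lemma~\ref{lem:markov} gives
\[
|c_j|t^j\le(16kd^2p'/j^2)^j\le(16/\lambda^2)^j\le4^{-j}.
\]
So the terms of degree above $k\lambda$ contribute at most $4^{-k\lambda}\le n^{-2k}$ in absolute value.

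Let $g(t)=t^k\sum_{j\le k\lambda}c_jt^j$. This polynomial has degree at most $k(\lambda+1)$. By (ii) it has no term of degree below $3k$. By (iii) and $n^{-2}\le m/N'$, it is bounded by $H=2(mp'/N')^k$ on $[0,p']$. We apply Lemma~\ref{lem:markov} again and evaluate at $p=p'/\beta^2$:
\[
|g(p)|\le H\sum_{j\ge3k}\left(\frac{8k^2(\lambda+1)^2}{\beta^2j^2}\right)^j\le2H\left(\frac{\lambda+1}\beta\right)^{6k}=\frac{2H}{(16\beta^5)^k}.
\]
Dividing by $p^k$ and adding the discarded terms, we get
\[
\varphi(p)\le4\left(\frac m{16\beta N}\right)^k+n^{-2k}\le5\left(\frac m{16\beta N}\right)^k.
\]

The expectation in \eqref{eq:moment} is thus at most $5(m/(16\beta))^k/k!$. If $X_s\ge k+m/(4\beta)$, then $\binom{X_s}k\ge(m/(4\beta))^k/k!$. Therefore
\[
\Pr\bigl[X_s+X_{s-1}\le m\text{ and }X_s\ge k+m/(4\beta)\bigr]\le5\cdot4^{-k}.
\]
Take a union bound over the at most $n$ choices of $m$, and recall that $X_s+X_{s-1}\le L_s$. Except with probability $5n\cdot4^{-k}$, we then have $X_s\le k+(X_s+X_{s-1})/(4\beta)$. This implies $X_s\le2k+X_{s-1}/(2\beta)$.
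\qed
\end{proof}

\subsection{Analysis}

We now prove Theorem~\ref{thm:quantum}. For each level $s$, cut the computation into windows of $L_s$ steps. Call a window of level $s\ge1$ \emph{bad} if the values found in it satisfy $X_s>2k+X_{s-1}/(2\beta)$. For fixed classes and fixed $x$, this depends only on the pairs printed in that window, and the window starts in some mixed state on $S$ qubits. We apply Lemma~\ref{lem:mixed} for each choice of the classes and $x$, average, and then apply Lemma~\ref{lem:qwindow}. This shows that the window is bad with probability at most $2^S\cdot5n\cdot4^{-k}=5n2^{-9S}$. There are at most $\lambda n^2$ windows, so with probability at least $1-1/n$ none is bad.

Hence there is a run in which no window is bad and at least $N_h/2$ values of class $h$ are found. For this run, let $Y_s$ be the sum of $X_s$ over the windows of level $s$. Then $Y_0\le T$ and $Y_h\ge N_h/2$. The windows are nested, so as in Section~\ref{sec:randomized},
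\[
Y_s\le\frac{Y_{s-1}}{2\beta}+2k\cdot\frac{2T}{L_s},\qquad\text{that is,}\qquad\beta^sY_s\le\tfrac12\beta^{s-1}Y_{s-1}+4\beta T.
\]
By induction, $\beta^sY_s\le8\beta T$ for all $s$. Since $\beta^h=\sqrt{N_h/k}$, this gives $T^2k\ge N_h^3/(16\beta)^2$. Finally $k=5S$, $N_h>n/(\lambda\beta)^2$ and $\beta=\Oh(\log^6n)$, so $T^2S=\tOm(n^3)$.
\qed

\subsection{A Matching Algorithm}

Batched Grover search, as used in~\cite{HM} for random lists, attains the bound on every list. For the intersection problem, load a group of $\tau$ entries of the first half. Search the second half for a position that holds a loaded value not yet found, print the pair, and repeat. While $r\ge1$ loaded common values remain, one search takes $\Oh(\sqrt{n/r})$ expected queries~\cite{BBHT}. So all of them are found after $\Oh(\sqrt{n\tau})$ expected queries. We stop after twice this number, and repeat the group $\Oh(\log n)$ times to succeed with high probability. The total is $\Oh(n^{3/2}\tau^{-1/2}\log n)$ steps with $\Oh(\tau\log n)$ qubits. For the duplicates problem, we load groups from the whole list and search for a second position of a loaded value.

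\begin{corollary}
Let $\log n\le S\le n$. With $\tO(S)$ bits, the randomized time complexity of the duplicates, intersection and LCS reporting problems is $\tilde\Theta(n^2/S)$. With $\tO(S)$ qubits, the duplicates and intersection problems with witnesses take $\tilde\Theta(n^{3/2}/\sqrt S)$ quantum steps.
\end{corollary}

\end{document}
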